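\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\veps}{\varepsilon}
\newcommand{\dd}{\mathfrak d}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fv}{\mathfrak v}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lessapprox}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\cc}{\mathrm{c.c.}}

\title[Small-data blow-up for the Euler--Poisson system]{Blow-up from arbitrarily small smooth data in plasma ion dynamics}
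\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the constant equilibrium of the one-dimensional Euler--Poisson system for ions, with Boltzmann electrons, is a limit of smooth compactly supported data that blow up in finite time. In the isothermal case, for every positive ion temperature, the data can be arbitrarily small in any Sobolev space $H^m(\R)$. The solution remains uniformly small while its gradient becomes infinite. Thus small-data global regularity fails in every $H^m$. In the pressureless case the data can be arbitrarily small in any $C^m(\R)$.
\end{abstract}

\maketitle

\section{Introduction}

The motion of ions in a one-dimensional electrostatic plasma with Boltzmann electrons is governed by
\begin{equation}\label{EP}
\rho_t+(\rho u)_x=0,\qquad \rho(u_t+uu_x)+K\rho_x=-\rho\phi_x,\qquad -\phi_{xx}=\rho-e^\phi .
\end{equation}
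The unknowns are the ion density $\rho>0$, the ion velocity $u$ and the potential $\phi$. The constant $K\ge0$ is the ratio of the ion and electron temperatures. The model is called \emph{isothermal} if $K>0$ and \emph{pressureless} if $K=0$.

The electric field makes \eqref{EP} weakly dispersive, and dispersion can prevent shocks. In three dimensions, small localized irrotational solutions are global, both with pressure \cite{GP} and without it \cite{EJW}. In one dimension, small localized solutions of the model for \emph{electrons} with a cubic pressure law are global \cite{GHZ}. For \eqref{EP}, global existence of small smooth solutions has remained open; see \cite{BCK} and, more recently, \cite{BCM}.

The known singularities of \eqref{EP} come from data that are already steep or far from equilibrium. For $K>0$, Bae, Choi and Kwon \cite[Theorem 1.1]{BCK} proved $C^1$ blow-up when the amplitude and energy are small and a Riemann function has a sufficiently negative slope. The slope required in their proof is at least of the order of the square root of the amplitude, so these data stay away from the equilibrium in $C^2$. Bae, Kim and Kwon \cite{BKK1} described the singularity for data close to a steep Burgers profile. For $K=0$, the criteria of Liu \cite{Liu} and of \cite[Theorem 1.2]{BCK} were improved by Choi, Kim, Koo and Tadmor \cite{CKKT}, and the profile was found in \cite{BKK2}. These results require $\rho_0-1$ or $\partial_xu_0$ to be of order at least one somewhere.

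In this paper we show that no such threshold is necessary, however many derivatives are taken into account.

\subsection{Main results}
We consider solutions with $(\rho,u,\phi)\to(1,0,0)$ as $|x|\to\infty$. Smooth data have a unique smooth solution on a maximal interval $[0,T_*)$, see \cite{LLS}. For $K>0$ it continues as long as $(\log\rho,u)$ is bounded in $W^{1,\infty}$, see \cite{BKK1}. The energy
\[
H=\int_\R \tfrac12\rho u^2+K(\rho\ln\rho-\rho+1)+\tfrac12\phi_x^2+(\phi-1)e^\phi+1\,dx
\]
is conserved, and $H\lesssim\|(\rho_0-1,u_0)\|_{L^2}^2$ when $\rho_0$ is uniformly close to $1$, see \cite{BCK}.

\subsubsection{Isothermal case}

\begin{theorem}[Isothermal case, $K>0$]\label{T1}
For every $K>0$ there is a constant $C=C(K)$ with the following property. For every integer $m\ge2$ and every sufficiently small $\veps>0$, there are data $(\rho_0-1,u_0)\in C_c^\infty(\R)$, supported in $[-\veps^{-C},\veps^{-C}]$, such that
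\[
\|(\rho_0-1,u_0)\|_{H^m(\R)}\le\veps\qquad\text{and}\qquad T_*\le\veps^{-C}.
\]
Moreover,
\[
\sup_{t<T_*}\|(\rho-1,u,\phi,\phi_x,\phi_{xx})(t)\|_{L^\infty}\le\veps,\qquad
\lim_{t\nearrow T_*}\|(\rho_x,u_x)(t)\|_{L^\infty}=\infty .
\]
\end{theorem}

The singularity is of the type found in \cite[Theorem 1.1]{BCK}, and the amplitude and energy are again small. The hypothesis on the slope is replaced by smallness of any prescribed number of derivatives. In particular, there are blow-up data converging to the equilibrium in all Sobolev norms at once.

The mechanism is as follows. Take two small waves, of amplitudes $\eta$ and $a$, that have the same frequency when seen from a right-going characteristic. Their beat attracts these characteristics at a rate $\sigma\approx a\eta$. A ripple placed on an attracting characteristic steepens like $e^{\sigma t}$, so a ripple of size $\eta^M$ breaks at a time $T\approx M\sigma^{-1}\log(1/\eta)$.

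Two wave trains long enough to act during this time have energy at least of order $(\eta^2+a^2)T\gtrsim\log(1/\eta)$. To make the energy small we use a special feature of \eqref{EP}: there is a wave number $k_1$ whose group velocity equals the characteristic speed. The nonlinear Schr\"odinger (NLS) equation for envelopes at $k_1$ turns out to be focusing for every $K>0$. The first wave can therefore be an envelope soliton, of energy $O(\eta)$, that travels with the characteristic. The second is a left-going train with $a\ll\eta$, and its energy $a^2T$ is small.

The idea that two resonant waves create an effective transport field which drives energy to high frequencies is due to Maspero and Murgante \cite{MM}; see also Langella, Maspero, Murgante and Terracina \cite{LMMT} for water waves. They obtain finite, arbitrarily large growth of high Sobolev norms on the torus. Here we work on the line and reach a singularity. The NLS approximation of \eqref{EP} was justified on the time scale $\eta^{-2}$ by Liu and Pu \cite{LP}, but we need longer times. We also use the Riccati equation of Lax \cite{Lax} as in \cite{BCK}, a normal form in the sense of Shatah \cite{Sh}, and a symmetrizer modelled on the construction of Hadamard states by G\'erard and Wrochna \cite{GW}.

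\subsubsection{Pressureless case}

\begin{theorem}[Pressureless case, $K=0$]\label{T2}
Let $K=0$. For every integer $m\ge1$ and every $\veps>0$ there are data $(\rho_0-1,u_0)\in C_c^\infty(\R)$ with $\|(\rho_0-1,u_0)\|_{C^m(\R)}\le\veps$ and $T_*<\infty$.
\end{theorem}

Along particle paths, $1/\rho$ solves a linear oscillator equation with coefficient $e^\phi$, see \cite{BCK}. It was observed in \cite{CKKT} that a prescribed oscillating coefficient can drive this equation to blow-up by resonance. We show that small periodic travelling waves of \eqref{EP} produce such a resonance themselves.

Section \ref{S2} contains the proofs: Theorem \ref{T1} is proved in Sections \ref{S21}--\ref{S25} and Theorem \ref{T2} in Section \ref{S26}. Section \ref{S3} states what remains open. Two coefficients are computed in the Appendix.

\section{Proof of the main theorems}\label{S2}

\subsection{Mass coordinates and a priori bounds}\label{S21}
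Put $c=\sqrt K$ and define $y$ by $d(y+ct)=\rho\,dx-\rho u\,dt$. This is the mass coordinate in a frame moving with speed $c$. We write $\partial=\partial_y$ (or a prime), $D=-i\partial$, $\dd=\partial_t-c\partial$, and
\[
v=1+w=1/\rho,\qquad g=e^\phi-\tfrac12\phi_x^2-1,\qquad \mu(k)=(1+k^2)^{-1}.
\]
The Poisson equation gives $g'=\phi_x$ and $g''=ve^\phi-1$, and $e^\phi=1+g+\frac12g'^2$. Hence \eqref{EP} becomes a system for $U=(w,u)$:
\begin{gather}
\dd w=\partial u,\qquad \dd u=\partial\Sigma[w],\qquad \Sigma[w]=\frac{Kw}{1+w}-g,\label{sys}\\
g=-\mu(D)\big(w+wg+\tfrac12(1+w)g'^2\big).\label{geq}
\end{gather}
If $\|w\|_{L^\infty}\le\veps_*$, a small constant, the contraction principle solves \eqref{geq}, and $g=g[w]$ is analytic in $w$ with $\|g\|_{W^{2,\infty}}\lesssim\|w\|_{L^\infty}$. By the maximum principle for $\phi$, this is the physical solution. Since $\mu(D)$ has kernel $\frac12e^{-|y|}$, the same iteration gives the pointwise bound
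\begin{equation}\label{loc}
|g[w]-g[\tilde w]|+|g[w]'-g[\tilde w]'|\lesssim e^{-|\cdot|/2}*|w-\tilde w|.
\end{equation}
For small smooth $w$ and $V_1$, the remainder $\cE=\Sigma[w+V_1]-\Sigma[w]-\Sigma'[w]V_1$ obeys the usual product estimates
\begin{equation}\label{rem}
\|\cE\|_{H^s}\lesssim\|V_1\|_{L^\infty}\|V_1\|_{H^s},\qquad \|\cE\|_{L^{3/2}}\lesssim\|V_1\|_{L^3}^2 .
\end{equation}
Linearizing $g''+1=ve^\phi$ and using $\phi'=vg'$, we find the self-adjoint operator
\begin{equation}\label{Sprime}
\Sigma'[w]=\lambda^2+\big(-\partial e^{-\phi}\partial+ve^{-\phi}\big)^{-1},\qquad \lambda=c/v .
\end{equation}

Until the end of Section \ref{S25} we assume $K>0$. Let
\[
\cD_\pm=\dd\pm\lambda\partial,\qquad r_\pm=u\mp c\log v,\qquad f_\pm=-v^{-1/2}r_\pm' .
\]
If $\dd w=\partial u$ and $\dd u=\partial(\Sigma[w]+F)$, direct differentiation gives
\begin{gather}
\cD_\pm r_\pm=-g'+F',\qquad \cD_\pm f_\pm=v^{-1/2}\big(\tfrac12f_\pm^2+g''-F''\big),\label{ric}\\
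v^{-1/2}f_\pm=\mp2\lambda'-\cD_\pm\log v .\label{fid}
\end{gather}

\begin{lemma}\label{L:apriori}
Let $U$ be the solution with data in $C_c^\infty$, and suppose that $\epsilon=\|U(0)\|_{H^2}$ is small. Then $\|U(t)\|_{L^\infty}\lesssim\epsilon^{2/3}$ for $t<T_*$, and $|f_\pm|\le\frac14$ for $t<T_*-16$. If $T_*<\infty$, then $\|U'(t)\|_{L^\infty}\to\infty$ as $t\nearrow T_*$.
\end{lemma}

\begin{proof}
As long as $|r_\pm|\le2\epsilon^{1/2}$, conservation of energy gives $\|U\|_{L^2}\lesssim\epsilon$. Then $|g'|\lesssim\epsilon$ by \eqref{loc}, and also $|g''|\le\frac1{128}$ and $v^{-1/2}\ge\frac23$. So $\cD_\pm f_\pm\ge\frac14f_\pm^2$ wherever $|f_\pm|\ge\frac14$. Thus $f_\pm\ge-\frac14$, and a value above $\frac14$ becomes infinite within $16$ units of time.

Let $t_0$ be the first time at which $\max_\pm\|r_\pm\|_{L^\infty}=\epsilon^{1/2}$, or $T_*$ if there is none. By \eqref{ric}, $|r_\pm|\le2\epsilon^{1/2}$ for $t<\min(t_0+16,T_*)$. Hence $|f_\pm|\le\frac14$ when $t\le t_0$ and $t<T_*-16$, and interpolation with the $L^2$ bound gives $|r_\pm|\lesssim\epsilon^{2/3}$ there. By \eqref{ric} this bound persists for $16$ more units of time, so $t_0=T_*$. Finally $|\cD_\pm f_\pm|\le f_\pm^2+1$, so the continuation criterion forces $1+\max_\pm\|f_\pm(t)\|_{L^\infty}\gtrsim(T_*-t)^{-1}$.
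\end{proof}

\begin{lemma}\label{L:speed}
Let $U,U^\sharp$ be smooth solutions on $[0,T_1]$, bounded by $C_0$ in $W^{1,\infty}$, with $|w|,|w^\sharp|\le\veps_*$. Suppose that their data agree on $[y_1-L,y_1+L]$. Then, for a constant $C=C(C_0,K)$,
\[
\sup_yf_\pm(y,T_1)\ge f^\sharp_\pm(y_1,T_1)-Ce^{CT_1-L/4}.
\]
\end{lemma}

\begin{proof}
Let $\mathsf e(t)=\sup_ye^{-|y-y_1|/4}\sum_\pm|r_\pm-r_\pm^\sharp|$. By \eqref{ric} and \eqref{loc}, $\mathsf e(t)\le\mathsf e(0)+C\int_0^t\mathsf e$, so $\mathsf e(t)\le Ce^{Ct-L/4}$. Consider the characteristic of $U^\sharp$ ending at $(y_1,T_1)$, and the characteristic of $U$ with the same starting point. Both stay within $CT_1$ of $y_1$, and we may assume $L\ge CT_1$. In this region $\lambda$, $v^{-1/2}$ and $g''$ are Lipschitz in $y$, and they differ for the two solutions by at most $Ce^{CT_1-L/4}$. Apply Gronwall's inequality first to the two curves and then to the two Riccati equations.
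\end{proof}

\subsection{A soliton crossed by a wave train}\label{S22}
Let $\Lambda=(K+\mu)^{1/2}$, $\omega(k)=k\Lambda(k)$ and $\Omega_\pm(k)=\pm\omega(k)-ck$. The $\Omega_\pm$ are the two branches of the dispersion relation of \eqref{sys}. We write
\[
\Sigma[w]=\Lambda(D)^2w+\cN(w),\qquad \cN(w)=\cN_2(w,w)+\cN_3(w,w,w)+\cdots
\]
with symmetric multilinear $\cN_i$. Their symbols are real, and that of $\cN_2$ is
\[
b(\xi,\xi')=-K-\tfrac12\mu(\xi+\xi')\big(\mu(\xi)+\mu(\xi')+\xi\xi'\mu(\xi)\mu(\xi')\big).
\]
A term $e^{i(\xi y-\tau t)}$ in $\cN$ forces the response $w=R(\xi,\tau)e^{i(\xi y-\tau t)}$, where
\begin{equation}\label{R}
R(\xi,\tau)=\frac1{(c+\tau/\xi)^2-\Lambda(\xi)^2}=\sum_\pm\frac{\pm\xi}{2\Lambda(\xi)(\tau-\Omega_\pm(\xi))} .
\end{equation}
In particular $R(\xi,0)=-(1+\xi^2)$, and we set $R(0,0)=-1$.

Define $k_1>1$ by $K(1+k_1^2)^2(k_1^2-1)=1$, and put
\[
\nu=ck_1(k_1^2-1),\qquad \beta=\frac{k_1^2-1}{2k_1},\qquad \kappa=k_1+\beta .
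\]
Note that $0<2\beta<k_1$ and $\nu>2c\beta$. Comparing coefficients, we get
\begin{equation}\label{cubic}
(1+k^2)\big((\nu+ck)^2-\omega(k)^2\big)=2c\nu(k-k_1)^2(k+\beta).
\end{equation}
Hence the only solutions of $\Omega_\pm(k)=\nu$ are $\Omega_+(k_1)=\Omega_-(-\beta)=\nu$. Moreover,
\[
\Omega_+'(k_1)=0,\qquad d:=-\tfrac12\Omega_+''(k_1)>0 .
\]
Since $\omega'=(K+\mu^2)/\Lambda$, the equation $\omega'=c$ reads $\mu^3+2K\mu=K$. So $\Omega_+'$ vanishes only at $\pm k_1$. Also $\Omega_-'<-c$, and $\Omega_+'\sim-1/(2ck^2)$ at infinity. On $(0,\infty)$ the function $\omega$ increases and $\omega/k$ strictly decreases. Thus $\omega$ is strictly subadditive there, and $0<\omega'(k)<\omega'(0)$.

Consider for the moment the phases $\theta_1=k_1y-\nu t$ and $\theta_2=-\beta y-\nu t$. The \emph{harmonic} $e^{ij\cdot\theta}$, $j\in\mathbb Z^2$, has wave number $\xi_j=j_1k_1-j_2\beta$ and frequency $\tau_j=(j_1+j_2)\nu$. Put $|j|=|j_1|+|j_2|$. We claim that
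\begin{equation}\label{nonres}
\text{if $0<|j|\le3$, then $\xi_j\neq0$, and $R(\xi_j,\tau_j)$ is finite unless $j=\pm e_1,\pm e_2$.}
\end{equation}
The first assertion follows from $2\beta<k_1$. The second is clear if $\tau_j=0$, and follows from \eqref{cubic} if $\tau_j=\pm\nu$. Otherwise $j_1j_2\ge0$, and $|\tau_j+c\xi_j|=|j_1|\omega(k_1)+|j_2|\omega(\beta)>\omega(|\xi_j|)$.

For $A\in\mathbb C$ and $a>0$ let
\begin{equation}\label{w12}
w^{(1)}=Ae^{i\theta_1}+ae^{i\theta_2}+\cc,\qquad w^{(2)}=R\,\cN_2(w^{(1)},w^{(1)}).
\end{equation}
Here $R$ acts on each harmonic, and the constant term proportional to $a^2$ is omitted. Let $\zeta^{(1)}$ be the primitive in $t$ of $cw^{(1)}$ with zero time average.

\begin{lemma}\label{L:coef}
There are real constants $\Gamma,\Gamma',c_1,c_2,\cC$, depending only on $K$, with $\Gamma>0$ and $\cC>0$, such that:
\begin{enumerate}
\item[(i)] the coefficient of $e^{i\theta_1}$ in $\cN_3(w^{(1)},w^{(1)},w^{(1)})+2\cN_2(w^{(1)},w^{(2)})$ is $(\Gamma|A|^2+\Gamma'a^2)A$;
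\item[(ii)] for real $A$, the time average of $c(w^{(1)})^2-cw^{(2)}-cw^{(1)}\partial\zeta^{(1)}$ is
\[
\fv=c_1A^2+c_2a^2+2\cC aA\cos(\theta_1-\theta_2).
\]
\end{enumerate}
\end{lemma}

The proof is in the Appendix. We now fix the parameters. The number $\delta>0$ is small and depends only on $K$. The number $M$ is large and will depend on $m$. Finally $\eta\to0$, and
\[
a=\eta^{1+\delta},\qquad \ell=\eta^{1+\delta/2},\qquad \sigma=4\cC\kappa a\eta,\qquad T=M\sigma^{-1}\log(1/\eta).
\]
Implicit constants may depend on $K$, $M$ and the number of derivatives, but not on $\eta$. Only finitely many derivatives are used for each $m$. In exponents such as $\eta^{-C\delta}$, the constant $C$ is absolute. We write $X\les Y$ for $X\lesssim\eta^{-C\delta^2}Y$; for instance, $T\les\eta^{-2-\delta}$. With $\gamma=k_1/(2\Lambda(k_1))$ and $\alpha^2=\gamma\Gamma/(2d)$, let
\begin{equation}\label{par}
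A(y)=\eta\sech(\alpha\eta y),\quad \nu_1=\nu+\gamma\big(\tfrac12\Gamma\eta^2+\Gamma'a^2\big),\quad \nu_2=\nu_1-\kappa(c_1\eta^2+c_2a^2).
\end{equation}

\begin{proposition}\label{P:approx}
There are $k_2=-\beta+O(\eta^2)$, with $\nu_2=\Omega_-(k_2)+O(a^2)$, an odd function $\psi$ with $\psi'$ a constant multiple of $A^2$, and a pair $U^0=(w^0,u^0)$ with the following properties. Set
\[
\theta_1=k_1y-\nu_1t,\qquad \theta_2=k_2y-\nu_2t+\psi(y),
\]
and form $w^{(1)},w^{(2)}$ from these phases and the amplitudes $A(y),a$. Then $U^0=O(a+\eta\la\eta y\ra^{-2})$ and
\begin{equation}\label{w0}
w^0=w^{(1)}+w^{(2)}+\eta^2\big(A_1(\eta y)e^{i\theta_1}+\cc\big)+O(\eta^3),
\end{equation}
together with all derivatives, where $A_1$ decays exponentially. Furthermore,
\[
\dd w^0=\partial u^0,\qquad \dd u^0=\partial(\Sigma[w^0]+F_1+F_2),
\]
where $\|F_1\|_{H^s}\lesssim\eta^4$, $\|\la\ell y\ra F_2\|_{H^s}\lesssim\eta^{7/2}$, and $\widehat F_2$ vanishes in a fixed neighbourhood of $\pm k_1$.
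\end{proposition}

\begin{proof}
We first construct the train. Consider the equation $\mathsf s^2w-\Sigma[w]=\text{const}$ for even, mean-zero functions of period $2\pi/|k_2|$. At $\mathsf s^2=\Lambda(k_2)^2$ its linearization has the symbol $\mu(k_2)-\mu(lk_2)$, $l\ge1$. This vanishes for $l=1$ and is bounded below for $l\geq 2$. Bifurcation from a simple eigenvalue \cite{CR} gives an exact travelling wave $w_{\rm per}=2a\cos\theta+O(a^2)$, of frequency $\Omega_-(k_2)+O(a^2)$, depending smoothly on $(a,k_2)$. As $\Omega_-'\ne0$, we can choose $k_2$ so that this frequency is $\nu_2$. Let $\Xi_{\rm per}$ be periodic with $k_2^2\Xi_{\rm per}''=w_{\rm per}$.

We set $w^0=\partial^2\Xi+\bar w$ and $u^0=\partial\dd\Xi-c\bar w$, where
\[
\Xi=\Xi_{\rm per}(\theta_2)+\sum_{i=1}^3\eta^i\sum_{0<|j|\le i}\Xi_{i,j}(\eta y)e^{ij\cdot\theta},\qquad \bar w=\sum_{i=2}^3\eta^i\bar w_i(\eta y),
\]
and all coefficients decay exponentially. Then $\dd w^0=\partial u^0$. The residual in the second equation is $\partial F$, with
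\[
F=\dd^2\Xi+K\bar w-\Sigma[w^0]-\text{const},
\]
and we use the constant of the periodic wave. Expand $F$ in powers of $\eta$, treating $a/\eta$ and the $O(\eta^2)$ shifts of $k_2,\nu_1,\nu_2$ as bounded parameters. The terms without a decaying factor cancel, because $w_{\rm per}$ is exact. Since $\xi_j\ne0$ for $j\neq0$, prescribing the expansion of $\Xi$ is equivalent to prescribing that of $w^0$. On the $j$-th harmonic of $w^0$, the linear part of $F$ is the Taylor expansion of $1/R$ at $(\xi_j,\tau_j)$.

We prescribe the envelope $A+\eta^2A_1(\eta y)+O(\eta^3)$ for the harmonic $e_1$. By \eqref{nonres}, at orders $\eta^2$ and $\eta^3$ every harmonic other than $\pm e_1,\pm e_2$ can be removed algebraically. At order $\eta^2$ this produces $w^{(2)}$. At order $\eta^3$ the harmonic $e_2$ gives $\Omega_-'(-\beta)\psi'=C'A^2$ with a real constant $C'$, and this defines $\psi$. The harmonic $e_1$ gives
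\[
dA''+\gamma(\Gamma A^2+\Gamma'a^2)A=(\nu_1-\nu)A,
\]
which holds by \eqref{par}.

At order $\eta^4$ we remove only the harmonics $\pm e_1$. With $A_0(Y)=\sech(\alpha Y)$, the equation is
\[
dA_1''+\gamma\Gamma\big(A_0^2(2A_1+\bar A_1)-\tfrac12A_1\big)=G,
\]
where $G$ is already determined and decays exponentially. The construction is invariant under $(y,t)\mapsto(-y,-t)$, so $\operatorname{Re}G$ is even and $\operatorname{Im}G$ is odd. The self-adjoint operator acting on $\operatorname{Re}A_1$ has the odd kernel $A_0'$, and the one acting on $\operatorname{Im}A_1$ has the even kernel $A_0$. Hence there is an exponentially decaying solution.

Let $F_2$ be the sum of the remaining terms of order $\eta^4$. They have exponentially decaying envelopes and harmonics $|j|\le4$, $j\ne\pm e_1$. The harmonics $\pm3e_2$ and $\pm4e_2$ do not occur, since a decaying term with harmonic $j_2e_2$ has order at least $|j_2|+2$. For all the other $j$, the inequality $2\beta<k_1$ gives $\xi_j\ne\pm k_1$. So the part of $F_2$ with frequencies near $\pm k_1$ is $O(\eta^\infty)$, and we move it to $F_1$. The rest of $F$ is $O(\eta^5)$ with its derivatives. By \eqref{loc} it also decays exponentially in $\eta|y|$, because for large $|y|$ the function $w^0$ is that close to a translate of the exact wave. Its $H^s$ norm is therefore $O(\eta^4)$.
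\end{proof}

From now on $\xi_j=j_1k_1+j_2k_2$ and $\tau_j=j_1\nu+j_2\Omega_-(k_2)$. These differ from the previous values by $O(\eta^2)$.

\subsection{Stability with a frequency cutoff}\label{S23}
Fix an even $\chi\in C_c^\infty(-2,2)$, with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$, and let $P=\chi(\eta^{\delta^2}D)$. For $V=(V_1,V_2)$ put $\|V\|_s=\|V\|_{H^s}+\ell\|\partial^{-1}V\|_{H^s}$. The function $\omega$ is analytic and $\omega''\sim1/(ck^3)$ at infinity. So there is $n=n(K)\geq3$ with $\sum_{i=2}^n|\omega^{(i)}(k)|\gtrsim\la k\ra^{-3}$. We take $\delta\ll1/n$.

\begin{proposition}\label{P:lin}
Let $I\subset[0,T]$ be an interval and let $t_0$ be one of its endpoints. Suppose that $V$ has its frequencies in the support of $P$ and solves
\begin{equation}\label{lin}
\dd V_1=\partial V_2,\qquad \dd V_2=\partial\big(\Lambda^2V_1+P(\cN'[w^0]V_1+G_1+G_2)\big),
\end{equation}
where $\widehat G_2$ vanishes in a fixed neighbourhood of $\pm k_1$. Then
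\[
\sup_I\|V\|_s+\eta^{2-1/n}\|V\|_{L^1_IW^{s,\infty}}\lesssim\eta^{-C\delta}\mathsf D,
\]
where $\mathsf D=\|V(t_0)\|_s+\|G_1\|_{L^1_IH^s}+\eta^{-1/2}\|\la\ell y\ra G_2\|_{L^2_IH^s}$.
\end{proposition}

\begin{proof}
Each derivative costs at most $\eta^{-\delta^2}$, which the sign $\les$ absorbs.

\emph{Step 1: the free flow.} Let $\Omega$ be either branch, and let $\Pi$ be the projection onto a set of frequencies where $|\Omega'|\ge\varsigma$. Change variables $k\mapsto\Omega(k)$ on each interval of monotonicity and use Plancherel's theorem in $t$. This gives the local smoothing estimate (cf.\ \cite{KPV})
\begin{equation}\label{kato}
\|\la\ell y\ra^{-1}e^{-it\Omega}\Pi Z\|_{L^2_tH^s}\lesssim(\ell\varsigma)^{-1/2}\|Z\|_{H^s}.
\end{equation}
By van der Corput's lemma, the kernel of $e^{-it\Omega}\chi(\eta^{\delta^2}D/2)^2$ is $\les|t|^{-1/n}$. The $TT^*$ argument then gives, for $Z$ with frequencies in the support of $P$,
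\begin{equation}\label{str}
\|e^{-it\Omega}Z\|_{L^{2n}_tW^{s,\infty}}\les\|Z\|_{H^s}.
\end{equation}

\emph{Step 2: a normal form.} Let $p_\pm=\frac12(V_1\mp\Lambda^{-1}V_2)$. Then $V_1=p_++p_-$ and
\[
p_t+i\Omega p=E(\cN'[w^0]V_1+G_1+G_2),\qquad \Omega=\operatorname{diag}(\Omega_+,\Omega_-),\qquad E_\pm=\mp\frac{P\partial}{2\Lambda}.
\]
Let $Z=(1+\ell\partial^{-1})p$, so that $\|Z\|_{H^s}\approx\|V\|_s$. Operators on $p$ are identified with the corresponding operators on $Z$, and all sizes refer to $Z\in H^s$. We call $\mathcal R$ \emph{local of size} $\varrho$ if $\|\la\ell y\ra\mathcal R\la\ell y\ra\|\les\varrho$.

The explicit operators below are built from two kinds of factors. The first are multiplications by functions $G(\eta y)e^{ij\cdot\theta}$, which shift frequencies by $\xi_j+O(\eta^{7/8})$, up to $O(\eta^\infty)$. The second are multipliers $\mathsf m(D)$ with $\ell|\mathsf m'|\lesssim\sup|\mathsf m|$, which act on the spaces with weights $\la\ell y\ra^{\pm1}$. So such an operator is local as soon as one factor $G$ decays exponentially.

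Write $w^{(1)}=\sum_{|j|=1}A_je^{ij\cdot\theta}$, with $A_{\pm e_1}=A$ and $A_{\pm e_2}=a$. The harmonics $\pm e_1$ lie on the branch $+$, and $\pm e_2$ on the branch $-$. For signs $\iota,\iota'$ let
\[
\Phi_j^{\iota\iota'}(k)=\Omega_\iota(k+\xi_j)-\Omega_{\iota'}(k)-\tau_j .
\]
By strict subadditivity, this vanishes only at $k=0$, when $\iota$ is the branch of $j$, and at $k=-\xi_j$, when $\iota'$ is the branch of $j$. The zeros are simple, since $|\omega'(\xi_j)|<\omega'(0)$. At infinity $|\Phi_j^{\iota\iota'}|$ tends to $\infty$, $|\tau_j|$ or $|\tau_j+2c\xi_j|$, none of which is zero. Define
\[
(\cT p)_\iota=E_\iota\sum_{j,\iota'}A_je^{ij\cdot\theta}\,t_j^{\iota\iota'}(D)p_{\iota'},\qquad
t_j^{\iota\iota'}(k)=\frac{2b(\xi_j,k)\big(1-\chi((k+\xi_j)/\ell)\big)}{i\Phi_j^{\iota\iota'}(k)} .
\]
Since $p=\partial(\partial+\ell)^{-1}Z$, the pole at $k=0$ costs a factor $1/\ell$. It costs nothing when $\cT$ is applied to the range of $E$. The truncated pole at $k=-\xi_j$ is compensated by the factor $\partial+\ell$ in $(1+\ell\partial^{-1})E$, because
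\[
(\partial+\ell)\circ A_je^{ij\cdot\theta}=A_je^{ij\cdot\theta}(\partial+i\xi_j+\ell)+(A_j'+ij_2\psi'A_j)e^{ij\cdot\theta}.
\]
It therefore costs $\eta/\ell=\eta^{-\delta/2}$ for $j=\pm e_1$, and nothing for $j=\pm e_2$.

Let $\cT_1$ and $\cT_2$ be the parts of $\cT$ with $j=\pm e_1$ and $j=\pm e_2$, respectively, acting on a small fixed neighbourhood of $k=0$ through a smooth cutoff. Then $\cT_1$ is local of size $\eta/\ell$, and $\|\cT_2\|\les a/\ell=\eta^{\delta/2}$. The rest of $\cT$ has norm $\les\eta^{1-\delta/2}$. The outputs of $\cT_1$ and $\cT_2$ lie near $\pm k_1$ and $\pm k_2$, so $(\cT_1+\cT_2)^2=O(\eta^\infty)$. Hence
\begin{equation}\label{inv}
(1-\cT)^{-1}=1+\cT_1+\cT_2+O(\eta^{1-2\delta}).
\end{equation}

Put $W=(1-\cT)Z$. By the choice of $t_j$, the first-order terms cancel in $W_t+i\Omega W$. Apart from the forcing, the following terms remain.
\begin{enumerate}
\item[(a)] The terms $EA_je^{ij\cdot\theta}2b(\xi_j,D)\chi((D+\xi_j)/\ell)V_1$. They are local of size $\eta^2$, except for a part of size $a\ell$ when $j=\pm e_2$. That part takes frequencies near $\mp k_2$ to frequencies near $0$.
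\item[(b)] The errors in replacing $2\cN_2(A_je^{ij\cdot\theta},V_1)$ by $A_je^{ij\cdot\theta}2b(\xi_j,D)V_1$. They are local of size $\eta^2$.
\item[(c)] The errors in commuting $\partial_t+i\Omega_\iota$ with $A_je^{ij\cdot\theta}$ inside $\cT$. For $j=\pm e_1$, the error in front of $t_j(D)$ is $e^{ij\cdot\theta}A'\Omega_\iota'(D+\xi_j)$, plus a local operator of size $\eta^3$. The pole at $0$ occurs only for $\iota=+$, and then $\Omega_+'(k+\xi_j)=O(k)$ cancels it in the first term. So this contribution is local of size $\eta^3/\ell$. For $j=\pm e_2$ we get a local term of size $a\eta^2/\ell$ from $\psi'$, and a term of size $a^3/\ell\le a^2$ from $\nu_2-\Omega_-(k_2)$.
\item[(d)] The second-order terms
\[
E\big(2\cN_2(w^{(2)},V_1)+3\cN_3(w^{(1)},w^{(1)},V_1)\big)-2\cT E\cN_2(w^{(1)},V_1),
\]
and the term coming from $A_1$ in \eqref{w0}. They are local of size $\eta^{2-\delta/2}$, unless both background factors come from the train. In that case they have size $a^2$.
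\item[(e)] Terms of higher order, of size $\eta^{3-\delta/2}$.
\end{enumerate}
Substituting \eqref{inv}, we obtain
\begin{equation}\label{W}
W_t+i\Omega W=\cK W+\tilde G,\qquad \cK=\cK_{\rm loc}+\cK_a+\cK_b+\cK_r .
\end{equation}
Here $\cK_{\rm loc}$ is local of size $\eta^{2-\delta}$, $\|\cK_a\|\les a^2$ and $\|\cK_r\|\les\eta^{3-3\delta}$. The operator $\cK_b$ is the exceptional part of (a). It has size $a\ell$, and neither its input nor its output lies near $\pm k_1$.

The forcing $\tilde G$ is bounded in $L^1_IH^s$ by $\eta^{-C\delta}\mathsf D$, except for the term $(1+\ell\partial^{-1})EG_2$. Let $W^\flat$ be the free response to this term, with $W^\flat(t_0)=0$. The dual of \eqref{kato}, with $\varsigma\approx\eta^{2\delta^2}$, gives $\|W^\flat\|_{L^\infty_IH^s}\lesssim\eta^{-C\delta}\mathsf D$. By \eqref{str} and the Christ--Kiselev lemma \cite{CK}, which permits the passage to retarded integrals since $2<2n$, the same bound holds in $L^{2n}_IW^{s,\infty}$, also after applying any bounded multiplier. As $T\|\cK\|\lesssim\eta^{-C\delta}$, we may subtract $W^\flat$ and assume
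\[
\mathsf D':=\|W(t_0)\|_{H^s}+\|\tilde G\|_{L^1_IH^s}\lesssim\eta^{-C\delta}\mathsf D .
\]

\emph{Step 3: frequencies away from $\pm k_1$.} Let $\Pi_c$ project onto the $+$ component and the frequencies $||k|-k_1|\le\eta^{3/4}$. Put
\[
X_c=\sup_I\|\Pi_cW\|_{H^s},\qquad X_o=\sup_I\|(1-\Pi_c)W\|_{H^s},\qquad X=X_c+X_o .
\]
Outside the window of half the width of $\Pi_c$, estimate \eqref{kato} holds with $\varsigma\approx\eta^{3/4}$. Note that
\[
(\ell\eta^{3/4})^{-1/2}\,\eta^{2-\delta}\,T^{1/2}\lesssim\eta^{1/8-C\delta},\qquad a^2T\les\eta^{\delta},\qquad a\ell T\les\eta^{\delta/2}.
\]
We apply Duhamel's formula to $(1-\Pi_c)W$, using the dual of \eqref{kato} for $\cK_{\rm loc}$. This gives
\begin{equation}\label{Xo}
X_o\les\mathsf D'+\eta^{1/9}X+\eta^\delta X+\eta^{\delta/2}X_o,\qquad\text{hence}\qquad X_o\les\mathsf D'+\eta^\delta X_c .
\end{equation}
If $\Pi$ is any frequency projection outside the half-width window, \eqref{kato} and Duhamel's formula also give
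\begin{equation}\label{locsm}
\eta^{2-\delta}\|\la\ell y\ra^{-1}\Pi W\|_{L^1_IH^s}\lesssim\eta^{1/9}(\mathsf D'+X).
\end{equation}

\emph{Step 4: frequencies near $\pm k_1$.} Write $\Pi_cW=(ze^{i\theta_1}+\cc,0)$, and consider $\Pi_c(\cK-\cK_r)\Pi_c$. The operators $\cT_1,\cT_2$ vanish on the range of $\Pi_c$. Among the harmonics with $|j|\le2$, only $0$ and $\pm2e_1$ take $\pm k_1$ into $\{k_1,-k_1\}$. These occur only in (d). In those terms the cutoff in $t_j$ is inactive, and $t_jE$ is smooth at $0$. So all symbols may be frozen at their central frequencies, with an error of size $\eta^{2+3/4}$.

If $(\xi,\tau)$ is the intermediate wave number and frequency in the last term of (d), then \eqref{R} gives
\[
-\sum_{\iota'}t_j^{+\iota'}(\xi)E_{\iota'}(\xi)=2b(\xi_j,\xi)R(\xi,\tau).
\]
This also holds in the limit $\xi\to0$, $\tau=0$, because $\Omega_+'(k_1)=0$. Thus (d) acts as $E_+$ applied to
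\[
3\cN_3(w^{(1)},w^{(1)},V_1)+2\cN_2(w^{(2)},V_1)+4\cN_2\big(w^{(1)},R\cN_2(w^{(1)},V_1)\big).
\]
This is the derivative with respect to $A$, in the direction $z$, of the expression in Lemma \ref{L:coef}(i). Using \eqref{par}, we find
\begin{equation}\label{nls}
iz_t=dz''+\gamma\Gamma\big(A^2(2z+\bar z)-\tfrac12\eta^2z\big)+\mathsf r .
\end{equation}

We estimate $\mathsf r$ in $L^1_IL^2$. The Taylor remainder of $\Omega_+$, the freezing error and $\cK_r$ contribute $\les\eta^{9/4}TX$. The term $\cK_{\rm loc}(1-\Pi_c)W$ is bounded by \eqref{locsm}. So is the part of $A^2(2z+\bar z)$ that is cut off by $\Pi_c$, since up to $O(\eta^\infty)$ it involves only the frequencies $|k|\ge\frac12\eta^{3/4}$ of $z$. The term $\cK_a(1-\Pi_c)W$ contributes $\les\eta^\delta X_o$. Therefore
\[
\|\mathsf r\|_{L^1_IL^2}\les\mathsf D'+\eta^{1/9}X+\eta^\delta X_o .
\]

After rescaling, \eqref{nls} is the focusing cubic NLS equation linearized at its ground state, with time variable $\eta^2t$. By Weinstein's theorem \cite{We}, this flow is bounded in $H^1$ on the symplectic complement of its four-dimensional generalized kernel, and grows at most linearly on that kernel. The flow preserves $\operatorname{Im}\int z_1\bar z_2$, so the linear bound also holds in $H^{-1}$, and by interpolation in $L^2$. As $1+\eta^2T\les\eta^{-\delta}$, we get
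\[
X_c\les\eta^{-\delta}\big(\mathsf D'+\eta^{1/9}X+\eta^\delta X_o\big).
\]
With \eqref{Xo}, this gives $X_c\les\eta^{-\delta}\mathsf D'+\eta^{\delta}X_c$. Hence $X\lesssim\eta^{-C\delta}\mathsf D$, and \eqref{inv} yields the bound for $\|V\|_s$.

Finally, \eqref{str} and \eqref{W} bound $\mathsf m(D)W$ in $L^{2n}_IW^{s,\infty}$ by $\eta^{-C\delta}\mathsf D\sup|\mathsf m|$, for any multiplier $\mathsf m$. By \eqref{inv}, $p$ is the sum of one such term, of terms $EA_je^{ij\cdot\theta}\mathsf m(D)W$ with $|\mathsf m|\lesssim1/\ell$, and of an error $O(\eta^{1-C\delta}\mathsf D)$ in $H^{s+1}$. H\"older's inequality in time completes the proof.
\end{proof}

\begin{corollary}\label{C:B}
For every $s\ge3$ and small $\eta$ there is a smooth pair $B=(w^B,u^B)$ on $[0,T]$, with $B(0)=U^0(0)$, such that
\begin{gather*}
\dd w^B=\partial u^B,\qquad \dd u^B=\partial(\Sigma[w^B]+F^B),\qquad \|F^B\|_{H^s}\lesssim\eta^s,\\
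\|B-U^0\|_{L^\infty_tH^s}\lesssim\eta^{3/2},\qquad \|B-U^0\|_{L^1_tW^{s,\infty}}\lesssim\eta^{1/(2n)} .
\end{gather*}
Proposition \ref{P:lin} remains true, for indices up to $s$, with $w^B$ in place of $w^0$.
\end{corollary}

\begin{proof}
Let $B=U^0+V$, where $V(0)=0$ and
\[
\dd V_1=\partial V_2,\qquad \dd V_2=\partial\big(\Lambda^2V_1+P(\cN(w^0+V_1)-\cN(w^0)-F_1-F_2)\big).
\]
This is an ordinary differential equation on band-limited functions. Apply Proposition \ref{P:lin} with an index $s'\ge s+s/\delta^2$, with $G_2=-F_2$ and $G_1=\cE-F_1$. The residuals contribute $\eta^{2-C\delta}$ to $\mathsf D$. By \eqref{rem}, $\cE$ contributes $\|V\|_{L^1L^\infty}\|V\|_{L^\infty H^{s'}}$. A continuity argument gives
\[
\sup_t\|V\|_{s'}\lesssim\eta^{2-C\delta},\qquad \|V\|_{L^1W^{s',\infty}}\lesssim\eta^{1/n-C\delta}
\]
on $[0,T]$. The residual is $F^B=(1-P)(F_1+F_2+\cN(w^0)-\cN(w^B))$, so $\|F^B\|_{H^s}\lesssim\eta^{\delta^2(s'-s)}\leq\eta^s$. The operator $\cN'[w^B]-\cN'[w^0]$ has norm $\lesssim\|V\|_{W^{s,\infty}}$ on $H^s$. It can therefore be included in $G_1$ and absorbed.
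\end{proof}

\subsection{Stability without the cutoff}\label{S24}
We will use the inequalities
\begin{equation}\label{interp}
\|V\|_{L^\infty}^2\lesssim\|V\|_{H^{-1/2}}\|V\|_{W^{1,\infty}},\qquad \|V\|_{L^3}^3\lesssim\|V\|_{H^{-1/2}}^2\|V\|_{W^{1,\infty}} .
\end{equation}
For the first, bound each Littlewood--Paley piece $\Delta_iV$ by $\min(2^i\|V\|_{H^{-1/2}},2^{-i}\|V\|_{W^{1,\infty}})$ and sum. For the second, use the pointwise bound $\min(2^{i/2}S(y),2^{-i}\|V\|_{W^{1,\infty}})$, where $S^2=\sum_i2^{-i}|\Delta_iV|^2$. This gives $|V|^3\lesssim S^2\|V\|_{W^{1,\infty}}$.

\begin{proposition}\label{P:action}
Let $B$ be as in Corollary \ref{C:B}, with $s$ large. Let $B+V$ be a smooth solution of \eqref{sys} on $[0,T_1]\subset[0,T]$, with $V(t)\in H^\infty$. Put
\[
X(t)=\sup_{t'\le t}\|V(t')\|_{H^{-1/2}},\qquad X_0=X(0)+\sup_t\|F^B\|_{H^3}.
\]
Assume that $\|V\|_{W^{1,\infty}}\lesssim1$ and $X\le\eta^{30}$. Then
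\[
X(t)\lesssim\eta^{-7}X_0\exp\Big(C_1\int_0^t\|V\|_{W^{1,\infty}}\Big),
\]
where $C_1$ depends only on $K$.
\end{proposition}

\begin{proof}
With $\cS=\Sigma'[w^B]$ we have $\dd V_1=\partial V_2$ and $\dd V_2=\partial(\cS V_1+\cE-F^B)$. Fix an integer $n_0\ge3+10/\delta^2$.

\emph{Low frequencies.} Fix $t_1\le T_1$ and $\varphi=(\varphi_1,\varphi_2)$ with $\|\varphi\|_{H^{n_0}}\le1$. Solve \eqref{lin} backwards from the value $\partial P\varphi$ at time $t_1$, with $w^B$ in place of $w^0$ and without forcing. Call the solution $\partial\Psi$. By Corollary \ref{C:B}, $\|\Psi\|_{H^{n_0-1}}\lesssim\eta^{-2}$. Since $\cS$ is self-adjoint,
\[
\frac d{dt}\big(\la V_1,\Psi_2\ra+\la V_2,\Psi_1\ra\big)=-\la\cE-F^B,\partial\Psi_1\ra-\la V_1,(1-P)\cN'[w^B]\partial\Psi_1\ra .
\]
The last term is $O(\eta^8X)$, and $\|(1-P)\varphi\|_{H^{1/2}}\lesssim\eta^{10}$. By \eqref{rem} and \eqref{interp}, $\|\cE\|_{L^{3/2}}\lesssim X^{4/3}\le\eta^{10}X$. As $T\le\eta^{-3}$, duality gives
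\begin{equation}\label{low}
\|V(t)\|_{H^{-n_0}}\lesssim\eta^{-5}X_0+\eta^5X(t).
\end{equation}

\emph{High frequencies.} We use the calculus of pseudodifferential operators with symbols in $S^r_{1,0}$, uniformly in $y$ and $t$. The sign $\equiv$ means equality modulo operators of a sufficiently negative fixed order. By \eqref{Sprime}, $\cS$ has order $0$ and principal symbol $\lambda^2$, where now $\lambda=c/v^B$. There is an operator $J$ of order $0$, with principal symbol $\lambda\operatorname{sgn}k$, such that
\[
\dd J\equiv J\partial J-\partial\cS .
\]
Indeed, for the first approximation the defect $\dd J-J\partial J+\partial\cS$ has order $0$. If the defect has symbol $\mathsf e$ of order $-i$, then adding to $J$ the symbol $\mathsf e/(2i\lambda|k|)$, cut off near $k=0$, lowers its order by one.

Let $G=J\partial$ and $z=V_2+JV_1$. Then
\[
\dd z\equiv Gz+\partial(\cE-F^B),\qquad \dd G\equiv G^2-\partial\cS\partial .
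\]
The self-adjoint operator $Y=-i(G-G^*)$ has principal symbol $2\lambda|k|$. Since $\partial\cS\partial$ is self-adjoint,
\[
\dd Y\equiv-i(G^2-G^{*2})=GY+YG^* .
\]
A self-adjoint parametrix $Q$ of $Y$ therefore satisfies $\dd Q+QG+G^*Q\equiv0$. The operators $J$ and $Q\partial$ have order $0$, so they are bounded on $L^3$ and $L^{3/2}$. By \eqref{rem} and \eqref{interp},
\[
\Big|\frac d{dt}\la Qz,z\ra\Big|\lesssim\|V\|_{W^{1,\infty}}X^2+X_0X+\|V\|^2_{H^{-n_0}} .
\]
Because $V$ is real, $z$ and $\bar z$ have principal parts $V_2\pm\lambda\operatorname{sgn}(D)V_1$. So the map $V\mapsto(z,\bar z)$ is elliptic, and G\aa rding's inequality gives
\[
\|V\|^2_{H^{-1/2}}\lesssim\la Qz,z\ra+C\|V\|^2_{H^{-n_0}} .
\]
We integrate, insert \eqref{low} and absorb the small multiples of $X^2$:
\[
X(t)^2\lesssim\eta^{-13}X_0^2+\int_0^t\|V\|_{W^{1,\infty}}X^2 .
\]
The constant in front of the integral involves only a fixed number of derivatives of $w^B$, and these tend to $0$ with $\eta$. So it depends only on $K$. Gronwall's inequality concludes the proof.
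\end{proof}

\subsection{Proof of Theorem \ref{T1}}\label{S25}

\emph{Step 1: the characteristics of $U^0$.} Let $\cD^0_\pm=\partial_t+(\pm\lambda^0-c)\partial$ be the characteristic derivatives of $U^0$. There are functions $\zeta_\pm$, of size $O(\eta)$ with their derivatives, such that
\begin{equation}\label{avg}
\cD^0_+(y+\zeta_+)=\fv+O(\eta^3),\qquad \cD^0_-(y+\zeta_-)=-2c+O(a^2+\eta^2\la\eta y\ra^{-2}).
\end{equation}
The same bounds hold for the $y$-derivatives of the errors. Here $\fv$ is as in Lemma \ref{L:coef}, with $A=A(y)$.

To see the first identity, write $\lambda^0-c=-cw^0+c(w^0)^2+O(\eta^3)$ and use \eqref{w0}. The corrector $\zeta^{(1)}$ removes the first-order terms. The second-order terms are $\fv$, plus terms of frequency close to $\pm\nu$ or $\pm2\nu$, and a second corrector removes the latter. For the second identity a first-order corrector suffices. It exists because the frequencies $\nu+2ck_1$ and $\nu-2c\beta$, seen along $\partial_t-2c\partial$, do not vanish.

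Let $\Theta=\theta_1-\theta_2$. Then $\Theta'=\kappa+O(\eta^2)$, and $-2\fv'=\sigma(A/\eta)\sin\Theta+O(\eta^3)$. Differentiate \eqref{avg} in $y$ and use \eqref{fid}. With $\varpi_\pm=v^0(1+\zeta_\pm')^{-2}=1+O(\eta)$, we obtain
\begin{equation}\label{rate}
\begin{aligned}
(v^0)^{-1/2}f^0_++\cD^0_+\log\varpi_+&=\sigma(A/\eta)\sin\Theta+O(\eta^3),\\
(v^0)^{-1/2}f^0_-+\cD^0_-\log\varpi_-&=O(a^2+\eta^2\la\eta y\ra^{-2}).
\end{aligned}
\end{equation}
By the choice of $\nu_2$ in \eqref{par}, the corrected phase $\tilde\Theta=\Theta+\kappa\zeta_+$ satisfies
\begin{equation}\label{phase}
\cD^0_+\tilde\Theta=\tfrac12\sigma\cos\tilde\Theta+O(\eta^3+\eta^4y^2).
\end{equation}
Choose $y_0=O(1)$ with $\tilde\Theta(y_0,0)=\pi/2$.

\emph{Step 2: the ripple.} Let $N=\eta^{-M_0}$, where $M_0\geq11$ will be fixed below in terms of $K$ alone. Put
\[
M=mM_0+30,\qquad h_0=\eta^M,\qquad \fm(t)=h_0e^{\sigma t},
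\]
so that $\fm(T)=1$. Choose $B$ in Corollary \ref{C:B} with $\|F^B\|_{H^3}\le h_0N^{-2}$. Let $\chi_1\in C_c^\infty$ be odd with $\chi_1'(0)=1$. Let $U^\sharp=B+V$ be the solution of \eqref{sys} with
\[
V(0)=\big(0,\,-h_0N^{-1}\chi_1(N(y-y_0))\big).
\]
Since $\chi_1$ is odd, $X_0\lesssim h_0N^{-2}$. The equation for $V$ is symmetrizable hyperbolic, with a nonlocal term of lower order. So the standard energy method gives a local solution $V\in C_tH^\infty$, which continues while $V$ is bounded in $W^{1,\infty}$ and small in $L^\infty$.

Let $h_\pm=f_\pm^\sharp-f_\pm^B$ and $\mathsf H(t)=\max_\pm\|h_\pm(t)\|_{L^\infty}$. Then $\|V\|_{W^{1,\infty}}\lesssim\mathsf H+\|V\|_{L^\infty}$. Let $[0,T_1]\subset[0,T]$ be the maximal interval on which
\begin{equation}\label{boot}
\mathsf H\le\tfrac12,\qquad \|V(t)\|_{L^\infty}\le\eta^{10}\fm(t),\qquad X\le\eta^{30}.
\end{equation}
Subtracting the Riccati equations \eqref{ric}, we get
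\[
\cD^\sharp_\pm h_\pm=(v^\sharp)^{-1/2}\big(f_\pm^Bh_\pm+\tfrac12h_\pm^2\big)+O(\eta^{10}\fm).
\]
Follow any characteristic of $U^\sharp$. Replacing $U^\sharp$ and $B$ by $U^0$ in the coefficients causes an error $O(\|B-U^0\|_{W^{1,\infty}}+\|V\|_{L^\infty})$, whose time integral is $O(\eta^\delta)$. The errors in \eqref{rate} have time integral $o(1)$, because $a^2T=o(1)$ and the $-$ characteristics move with speed close to $-2c$. So, after multiplying $\varpi_\pm h_\pm$ by an integrating factor $1+o(1)$, we obtain a function $\hat h=(1+o(1))h_\pm$ with
\begin{equation}\label{hhat}
\frac{d\hat h}{dt}=\sigma S(t)\hat h+\big(\tfrac12+o(1)\big)\hat h^2+O(\eta^{10}\fm),\qquad |\hat h(0)|\lesssim h_0 .
\end{equation}
Here $S=(A/\eta)\sin\Theta$ for the $+$ family and $S=0$ for the $-$ family, so $|S|\le1$.

\emph{Step 3: upper bounds.} While $\fm\le\eta^3$, equation \eqref{hhat} and a continuity argument give $\mathsf H\lesssim\fm$. Consequently $\mathsf H\lesssim\eta^{-3}\fm$ on all of $[0,T_1]$.

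If $|\hat h|\ge8\sigma$, then $d\hat h/dt\ge\frac14\hat h^2$. Thus $\hat h\ge-8\sigma$ throughout, and $\hat h(t)\ge8\sigma$ implies $T_1-t\le4/\hat h(t)$. Hence
\[
\mathsf H(t)\lesssim\sigma+\min\{1,(T_1-t)^{-1}\}.
\]
The part of $[0,T]$ where $\fm\ge\eta^3$ has length $3\sigma^{-1}\log(1/\eta)$, and $T\le\eta^{-3}$. It follows that
\[
\int_0^{T_1}\|V\|_{W^{1,\infty}}\le C\log(1/\eta),
\]
with $C$ independent of $M$ and $M_0$. Proposition \ref{P:action} now gives $X\lesssim\eta^{-C_2}h_0N^{-2}$, with $C_2=C_2(K)$. By \eqref{interp},
\[
\|V(t)\|_{L^\infty}^2\lesssim\eta^{-C_2-3}N^{-2}\fm(t)^2 .
\]
We fix $M_0$ with $2M_0\ge C_2+25$. Then the last two inequalities in \eqref{boot} are strictly improved. So either $T_1=T$ or $\mathsf H(T_1)=\frac12$.

\emph{Step 4: growth.} Follow the $+$ characteristic of $U^\sharp$ that starts at $y_0$. By \eqref{avg}, it stays in $|y|\lesssim\eta^{-2\delta}$. Along it, \eqref{phase} holds up to an error whose time integral is $O(\eta^\delta)$. Since $\pi/2$ is a stable zero of the cosine, $\tilde\Theta=\pi/2+O(\eta^\delta)$. Hence $S=1-O(\eta^\delta)$ and $\sigma\int_0^{T_1}(1-S)=o(1)$. Also $\hat h(0)=(1+o(1))h_0$. Dropping the nonnegative quadratic term in \eqref{hhat}, we get
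\[
\hat h(t)\ge(1-o(1))\fm(t).
\]
As $\fm(T)=1$, this excludes $T_1=T$. So $\mathsf H(T_1)=\frac12$. Since $h_\pm\gtrsim-\sigma$ and $f^B_\pm=O(\eta)$, there are a sign and a point $y_1$ with
\begin{equation}\label{big}
f^\sharp_\pm(y_1,T_1)\ge\tfrac25 .
\end{equation}

\emph{Step 5: cutting off the train.} Let $L=C_3T$, with $C_3=C_3(K)$ large. Let $U$ be the solution with data $\chi((y-y_1)/L)\,U^\sharp(y,0)$. These data are smooth and compactly supported, and
\[
\|U(0)\|_{H^m}\lesssim\eta^{1/2}+aT^{1/2}+h_0N^m\lesssim\eta^{\delta/3}.
\]
Suppose that $T_*>T_1+16$. Lemma \ref{L:apriori} then shows that $U$ is uniformly small and $|f_\pm|\le\frac14$ on $[0,T_1]$. But Lemma \ref{L:speed} and \eqref{big} give $\sup f_\pm(\cdot,T_1)\ge\frac25-o(1)$. This contradiction proves $T_*\le T+16\le\eta^{-3}$.

At $t=0$, the change of variable $dx=v\,dy$ changes the small $H^m$ norm and the length of the support by bounded factors. Take $\eta=\veps^{6/\delta}$ and translate. The data then have norm $O(\veps^2)$ and support in $[-\veps^{-C},\veps^{-C}]$, and $T_*\le\veps^{-C}$, with $C=18/\delta$. The remaining assertions follow from Lemma \ref{L:apriori} and $\|g\|_{W^{2,\infty}}\lesssim\|w\|_{L^\infty}$. \qed

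\subsection{Proof of Theorem \ref{T2}}\label{S26}
Now $c=0$, and \eqref{sys} gives
\begin{equation}\label{osc}
v_{tt}+q[w]\,v=1,\qquad q[w]=e^\phi=1+g+\tfrac12g'^2 .
\end{equation}
Let $L^1_{\rm ul}$ be the space with norm $\sup_y\|w\|_{L^1(y,y+1)}$. The operator $\mu(D)$ maps $L^1_{\rm ul}$ into $W^{1,\infty}$. So \eqref{geq} defines $q$ as an analytic map from a small ball of $L^1_{\rm ul}$ into bounded continuous functions, and \eqref{loc} still holds. In this ball, \eqref{osc} is an analytic differential equation for $(w,w_t)$, whatever the sign of $v$. By uniqueness, a classical solution of \eqref{EP} with small data coincides with the solution of this equation while the latter stays in the ball. It suffices to find small compactly supported data whose solution stays in the ball until $v$ becomes negative somewhere.

\emph{Step 1: a resonant travelling wave.} Let $\mathsf v$ be a small periodic oscillation about $1$ solving
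\[
\mathsf v''+q_*\mathsf v=1,\qquad q_*=\exp\big(\tfrac12\mathsf s^2(1-\mathsf v^2)\big).
\]
Then $v=\mathsf v(t-y/\mathsf s)$, $u=\mathsf s(1-v)$ is a travelling wave, with $g=-\mathsf s^2v+\text{const}$ and $q=q_*$. Take $\mathsf v$ even. Let $\varrho$ be its first Fourier coefficient and $\omega_*$ its frequency, so that $\omega_*^2=1-\mathsf s^2+O(\varrho^2)$. Consider Hill's equation
\begin{equation}\label{hill}
z''+q_*(t)z=0
\end{equation}
for $\mathsf s^2$ near $\frac59$, where $\omega_*\approx\frac23$.

At $\mathsf s^2=\frac59$ we have $q_*=1-\frac59w-\frac{10}{81}w^2+\frac{275}{2187}w^3+\cdots$ and
\[
w''+\tfrac49w-\tfrac{55}{81}w^2+\tfrac5{2187}w^3+\cdots=0 .
\]
To leading order, the second and third Fourier coefficients of $w$ are therefore $-\frac{55}{108}\varrho^2$ and $\frac{3035}{15552}\varrho^3$. The first three Fourier coefficients of $q_*$ are then $q_i\varrho^i$ to leading order, with
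\[
q_1=-\tfrac59,\qquad q_2=\tfrac{155}{972},\qquad q_3=\tfrac{2225}{15552}.
\]
On antiperiodic functions, $\partial_t^2+q_*$ has two eigenvalues near $1-\frac94\omega_*^2$, associated with the modes $e^{\pm3i\omega_*t/2}$. The intermediate modes $e^{\pm i\omega_*t/2}$ have eigenvalue close to $\frac89$. Eliminating all other modes, we find that the two resonant modes are coupled by
\[
\big(q_3-\tfrac94q_1q_2+\tfrac{81}{64}q_1^3+o(1)\big)\varrho^3=\big(\tfrac{325}{2592}+o(1)\big)\varrho^3 .
\]
So the two eigenvalues are distinct. By the intermediate value theorem we can choose $\mathsf s$ so that their sum is zero. Then $0$ lies in an instability interval \cite{MW}, and \eqref{hill} has the Floquet multipliers $-e^{\pm\sigma\tau}$, where $\tau=2\pi/\omega_*$ and $\sigma>0$. We fix such a wave, with $\varrho$ so small that its $C^m$ norm is much less than $\veps$. Let $z_*$ be a growing Floquet solution. Then $e^{-\sigma t}z_*$ is antiperiodic, so it takes both signs.

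\emph{Step 2: a periodic solution that breaks.} Work with functions of period $\mathsf s\tau$ in $y$. Linearize \eqref{osc} at the wave, and let $\mathcal M$ be the time-$\tau$ map on $L^1\times L^1$. The derivative of $q[\cdot]$ gains one derivative in $y$. So $\mathcal M$ is multiplication by a smooth matrix with eigenvalues $-e^{\pm\sigma\tau}$, plus an operator that gains one derivative and is therefore compact. Outside the disc of radius $e^{\sigma\tau}$, its spectrum consists of isolated eigenvalues of finite multiplicity, with smooth generalized eigenfunctions.

Choose $\sigma'\in(\sigma,\sigma+\frac{\sigma}{2(m+1)})$ such that the circle of radius $e^{\sigma'\tau}$ avoids the spectrum. Let $\mathcal U$ be the finite-dimensional spectral subspace for the exterior of this circle. Since $\int w_t\,dy$ is conserved, the second components of the elements of $\mathcal U$ have mean zero.

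We use the Lyapunov--Perron method on an interval $[0,T]$. Integrate the $\mathcal U$ component backwards from zero at time $T$, and the other component forwards. In the norm $\sup_te^{-\sigma't}\|\cdot\|_{L^1}$ this is a contraction, provided that $\|V^0\|_{L^1}e^{\sigma'T}$ is small. For each such $V^0$ we obtain a perturbation $V=(V_1,\partial_tV_1)$ of the wave that solves \eqref{osc}, depends continuously on $V^0$, and satisfies
\[
V(0)-V^0\in\mathcal U,\qquad \|V(t)\|_{L^1}\lesssim\|V^0\|_{L^1}e^{\sigma't},
\]
with constants independent of $T$.

Let $\chi_2\in C_c^\infty$ have mean zero and $\chi_2(0)=1$. For large $N$ and a fixed large $C_4$, take
\[
h_0=N^{-m-1},\qquad V^0=h_0\chi_2(Ny)\big(z_*(0),z_*'(0)\big),\qquad T=\sigma^{-1}\log(C_4/h_0).
\]
Then $\|V^0\|_{L^1}e^{\sigma'T}\lesssim N^{-1/2}$ and $\|V(0)\|_{C^m}\lesssim N^{-1}$. The second component of $V(0)$ has mean zero, so it is the derivative of a small periodic velocity. At $y=0$,
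\[
\partial_t^2V_1+q_*V_1=-(q-q_*)(\mathsf v+V_1),\qquad |q-q_*|\lesssim h_0N^{-1}e^{\sigma't}.
\]
Duhamel's formula gives $V_1(0,t)=h_0z_*(t)+O(N^{-1/2})$ on $[0,T]$. For $C_4$ large, it follows that $v(0,t_1)\le-1$ at some time $t_1\le T$. We now fix $N$.

\emph{Step 3: compact support.} This periodic solution is joined to the equilibrium by a continuous path $U_\alpha$, $\alpha\in[0,1]$, of solutions with the same period in $y$. First increase the amplitude of the travelling wave from $0$ to $\varrho$, adjusting $\mathsf s$ to keep the period $2\pi\mathsf s/\omega_*$ fixed. Then increase the ripple from $0$ to $V^0$. All these solutions remain well inside the ball on $[0,T]$, and their data are small in $C^m$. After a small perturbation with fixed endpoints, the data depend smoothly on $\alpha$.

Take the data $U_{\chi(y/L)}(y,0)$. They are smooth and compactly supported, and small in $C^m$ for large $L$. By \eqref{loc}, the function $w_{\chi(y/L)}(y,t)$ solves \eqref{osc} up to an error that tends to zero in $L^1_{\rm ul}$ as $L\to\infty$. By Gronwall's inequality, the exact solution differs from it by $o(1)$ in $L^1_{\rm ul}$ on $[0,T]$. Hence $q(0,t)$ converges uniformly to the coefficient of Step 2, and \eqref{osc} at $y=0$ gives $v(0,t_1)<0$ for large $L$. Therefore $T_*\le t_1$. Returning to the variable $x$ changes the $C^m$ norm of the data by a bounded factor. \qed

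\section{Discussion}\label{S3}

Theorem \ref{T1} settles the question of small-data global regularity for the isothermal model in unweighted Sobolev spaces. Because of the bound on the support, the same data are small in the norm $\|\la x\ra^{\alpha}\cdot\|_{H^m}$ for every $\alpha<1/C(K)$. They are not small in strongly weighted norms such as $\|\la x\ra\cdot\|_{H^m}$. Global existence for small, strongly localized data remains open.

Theorem \ref{T2} is weaker than Theorem \ref{T1}, since its data need not have small energy. When $K=0$, no wave number has a group velocity equal to the characteristic speed, so the soliton of Section \ref{S22} has no counterpart. We do not know whether pressureless solutions with data small in $H^m(\R)$, for large $m$, can blow up.

\section{Appendix: proof of Lemma \ref{L:coef}}

The form of the two expressions, and the reality of the constants, follow from \eqref{w12} and the reality of the symbols. It remains to compute $\Gamma$ and $\cC$.

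\subsection{The NLS coefficient}
We may take $a=0$. Let $\mu_1=\mu(k_1)\in(0,\frac12)$ and $\mu_2=\mu(2k_1)=\mu_1/(4-3\mu_1)$. Then $K=\mu_1^3/(1-2\mu_1)$. Put
\[
b_0=2K+\mu_1(1+\mu_1),\qquad b_2=K+\tfrac12\mu_1\mu_2(3-\mu_1).
\]
From the formula for $b$,
\[
2b(k_1,-k_1)=2b(k_1,0)=-b_0,\qquad b(k_1,k_1)=b(2k_1,-k_1)=-b_2 .
\]
Since $R(0,0)=-1$ and $R(2k_1,2\nu)=(\mu_1-\mu_2)^{-1}$,
\[
w^{(2)}=b_0|A|^2-\frac{b_2}{\mu_1-\mu_2}\big(A^2e^{2i\theta_1}+\cc\big).
\]
By \eqref{geq},
\[
\cN_3(w,w,w)=Kw^3+\mu(D)\big(wg_2+g_1'g_2'+\tfrac12wg_1'^2\big),
\]
where $g_1=-\mu(D)w$ and $g_2=-\mu(D)(wg_1+\frac12g_1'^2)$. For $w=w^{(1)}$,
\[
g_2=\mu_1(1+\mu_1)|A|^2+\tfrac12\mu_1\mu_2(3-\mu_1)\big(A^2e^{2i\theta_1}+\cc\big).
\]
So the coefficient of $|A|^2Ae^{i\theta_1}$ in $\cN_3$ is
\[
b_3=3K+\tfrac12\mu_1^2(3+\mu_1)-\tfrac12\mu_1^2\mu_2(1-2\mu_1)(3-\mu_1)\ge3K+\tfrac32\mu_1^2,
\]
where we used $\mu_2(3-\mu_1)\le\mu_1$. Now $\Gamma=b_3-b_0^2+2b_2^2/(\mu_1-\mu_2)$, and the last term is at least $4K^2$. Therefore
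\[
\Gamma\ge K(1-2\mu_1)(3+2\mu_1)+\tfrac32\mu_1^2-\mu_1^2(1+\mu_1)^2=\tfrac12\mu_1^2+\mu_1^3+\mu_1^4>0 .
\]

\subsection{The beat coefficient}
We have $\partial\zeta^{(1)}=-\frac c\nu\big(k_1Ae^{i\theta_1}-\beta ae^{i\theta_2}\big)+\cc$ The coefficient of $Aa\,e^{i(\theta_1-\theta_2)}$ in $w^{(2)}$ is $-2(1+\kappa^2)b(k_1,\beta)$. Hence
\[
\frac{\cC}c=2+\frac{c(k_1-\beta)}\nu-2K(1+\kappa^2)-\mu_1-\mu(\beta)-k_1\beta\mu_1\mu(\beta).
\]
With $\mathsf x=k_1^2>1$,
\[
\frac{c(k_1-\beta)}\nu=\frac{\mathsf x+1}{2\mathsf x(\mathsf x-1)},\quad 1+\kappa^2=\frac{9\mathsf x^2-2\mathsf x+1}{4\mathsf x},\quad \mu(\beta)=\frac{4\mathsf x}{(1+\mathsf x)^2},\quad k_1\beta=\frac{\mathsf x-1}2 .
\]
The second and third terms of $\cC/c$ add up to $(\mathsf x-5)/(2(1+\mathsf x)^2)$, and we obtain
\[
\cC=c\,\frac{(\mathsf x-1)(4\mathsf x^2+3\mathsf x+3)}{2(1+\mathsf x)^3}>0 .
\]
This completes the proof. \qed

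\end{document}
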